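\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\mf}{\mathfrak}
\newcommand{\xra}{\xrightarrow}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\CC}{\operatorname{C}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\fmod}{\operatorname{mod}}
\newcommand{\RHom}{\mathbf{R}\!\Hom}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
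\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{theorem}

\begin{document}

\title[Totally Reflexive Modules]
{Totally Reflexive Modules and \\ Wild Representation Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Totally reflexive module, Gorenstein ring, wild representation type}

\subjclass[2020]{Primary 13C60, 16G60. Secondary 13D02, 13H10}

\begin{abstract}
A finite module over a noetherian local ring $(R,\mf m,k)$ is called totally
reflexive if its Gorenstein dimension is zero. We prove: If $R$ has a non-free
totally reflexive module, then either $R$ is Gorenstein or its totally reflexive
modules form a wild category. When, in the second case, $R$ is henselian and $k$
is algebraically closed, the category of finite dimensional modules over each
finitely generated $k$-algebra is representation equivalent to a full
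subcategory of totally reflexive $R$-modules.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\mf m,k)$ be a commutative noetherian local ring. A complex $T$ of finite
free $R$-modules is \emph{totally acyclic} if both $T$ and $\Hom_R(T,R)$ are exact.
The cokernels of the differentials of such complexes are the \emph{totally
reflexive} modules, that is, the finite modules of Gorenstein dimension zero.

Total reflexivity of one well chosen module forces $R$ to be Gorenstein. Auslander
and Bridger \cite{AB} proved this for the syzygies of $k$. Iyengar and
Sather-Wagstaff \cite{IS} proved it for $R$ viewed as a module through a finite
contracting endomorphism, and Rahmati \cite{Ra} deduced their result from a
characterization of Gorenstein modules. In this paper we determine what an
\emph{arbitrary} non-free totally reflexive module forces: either the ring is
Gorenstein, or the problem of classifying its totally reflexive modules contains
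that of classifying the finite dimensional modules over every finitely generated
$k$-algebra.

We write $\cG(R)$ for the category of totally reflexive $R$-modules, and $\nu(M)$
for the minimal number of generators of $M$. For an associative $k$-algebra
$\Lambda$, the category of $\Lambda$-modules of finite rank over $k$ is denoted
$\fmod\Lambda$.

\begin{itheorem}
\label{theorem1}
Assume that $R$ is not Gorenstein and has a non-free totally reflexive module,
and let $\Lambda$ be a finitely generated $k$-algebra. There exist an $R$-linear
functor $\Psi\colon\cG(R)\to\fmod\Lambda$, positive integers $c$ and $d$, and a totally
reflexive module $\Phi(A)$ for each $A$ in $\fmod\Lambda$, such that:
\begin{enumerate}[\quad\rm(a)]
\item $\Psi\Phi(A)\cong A^d$; in particular, $\Phi(A)\cong\Phi(A')$ implies $A\cong A'$.
\item $\nu(\Phi(A))\le c\rank_kA$ and $\rank_k\Psi(M)\le c\,\nu(M)$ for all $A$ and $M$.
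\item If $k$ is algebraically closed, then $d=1$.
\item If $R$ has a coefficient field, then $\Phi$ is an exact functor and the
isomorphism in {\rm(a)} is natural.
\end{enumerate}
\end{itheorem}

Christensen, Piepmeyer, Striuli, and Takahashi \cite[Theorem~B]{CPST} proved, under
the same hypotheses, that $\cG(R)$ has infinitely many indecomposable objects up to
isomorphism. The problem of how complex this category has to be was then taken up
by Christensen, Jorgensen, Rahmati, Striuli, and Wiegand \cite{CJRSW}. They
construct infinite families of indecomposable modules of unbounded size when
$\mf m^3=0$ and $R$ has an exact zero divisor; for families over certain rings of
higher dimension see \cite{CGT,Ta}. Such families exist in tame categories as
well, so they do not decide the representation type. For the particular rings
$k[x,y_1,\dots,y_n]/(x^2,(y_1,\dots,y_n)^2)$ with $n\ge2$, wildness follows from
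Rangel Tracy's description \cite{RT} of $\cG(R)$. Theorem~\ref{theorem1} needs no
assumption on the structure of the ring or of the given module.

Under the usual hypotheses of representation theory we also control morphisms.

\begin{itheorem}
\label{theorem2}
Assume, in addition, that $R$ is henselian and $k$ is algebraically closed. For
every finitely generated $k$-algebra $\Lambda$ there is a representation equivalence
from a full subcategory of $\cG(R)$ to $\fmod\Lambda$.
\end{itheorem}

A \emph{representation equivalence} is a functor that is full, dense, and reflects
isomorphisms. Theorem~\ref{theorem2} is proved in Section~\ref{sec:type}, where we
also show that an artinian algebra with $\cG(R)$ tame and non-trivial is Gorenstein.

\section{Injective resolutions and Bass numbers}

The hypothesis that $R$ is not Gorenstein enters the paper only through the theorem
of this section. Complexes are indexed homologically, $\Sigma$ is the shift, and
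$\CC_i(T)$ stands for $\Coker(T_{i+1}\to T_i)$. We write $\ell$ for length and set
$\mu^n(M)=\rank_k\Ext^n_R(k,M)$.

\begin{theorem}
\label{bass}
If $R$ is not Gorenstein, then the sequence $(\mu^n(R))_{n\ge0}$ is unbounded.
\end{theorem}

Whether this holds was asked by Huneke, and special cases are settled in
\cite{CSV,JL}. As we know of no reference for the general statement, we prove it
here, by a semicontinuity argument.

\begin{chunk}
\label{witt}
Let $R$ be complete with $k$ algebraically closed. In residual characteristic zero
set $O=k[[t]]$, and otherwise let $O$ be the ring of Witt vectors of $k$. This is a
discrete valuation ring, and there is a local homomorphism $O\to R$ inducing the
identity on $k$. For $z\in k$ let $[z]\in O$ be the constant power series,
respectively the Teichm\"uller representative, of $z$.
\end{chunk}

\begin{lemma}
\label{semicontinuity}
In the setting of {\rm\ref{witt}}, let $\phi_0,\dots,\phi_s\colon L\to L'$ be homomorphisms
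of $R$-modules of finite length. The function
\[
(z_1,\dots,z_s)\longmapsto \ell\big(\Coker(\phi_0+[z_1]\phi_1+\dots+[z_s]\phi_s)\big)
\]
is upper semicontinuous for the Zariski topology on $k^s$.
\end{lemma}

\begin{proof}
Lengths may be computed over $O$. The cokernel has a presentation matrix over $O$
whose entries are fixed polynomials in $[z_1],\dots,[z_s]$. Its length is at least
$m$ if and only if all maximal minors have valuation at least $m$. This means that
their first $m$ coefficients, respectively Witt components, vanish, and these are
polynomial functions of $z_1,\dots,z_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bass}]
There is a flat local homomorphism from $R$ to a complete local ring with
algebraically closed residue field, whose maximal ideal is generated by $\mf m$; see
\cite[$0_{\mathrm{III}}$ (10.3.1)]{EGA}. It preserves Bass numbers, so we may assume
that $R$ is as in \ref{witt}. Set $b_i=\mu^i(R)$ and $\delta=\dim R$, and suppose that
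$b_i\le b$ holds for all $i$.

Let $F$ be a minimal free resolution of a dualizing complex, normalized so that
$\RHom_R(k,F)\simeq k$. One has $\rank F_i=b_i$ for all $i$, and $\HH_i(F)=0$ for
$i>\delta$. Since $R$ is not Gorenstein, $F$ is unbounded, and hence $b_i\ge1$ for
$i\ge\delta$. For $j\ge\delta$ the complex $F^{(j)}=\Sigma^{-j}F_{\ge j}$ is a free
resolution of $C_j=\CC_j(F)$.

The complex $F_{<j}$ is finite free and minimal, so $\Ext^m_R(k,F_{<j})$ has rank
$\sum_{i<j}b_ib_{m+i}$. The exact sequence $0\to F_{<j}\to F\to F_{\ge j}\to0$
therefore gives
\[
\Big|\,\mu^n(C_j)-\sum_{l=0}^{j-1}b_{j-1-l}\,b_{n-l}\,\Big|\le1\,.
\]
When $j>n\ge\delta$, the terms with $0\le l\le n-\delta$ are positive. Let $K$ be the
Koszul complex on $e$ minimal generators of $\mf m$, and set
\[
\varepsilon_n(j)=\mu^n(K\otimes_RC_j)=\sum_{l=0}^e\binom el\mu^{n+l}(C_j)\,.
\]
The preceding estimate yields
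\begin{align}
\label{upper}
\varepsilon_n(j)&\le 2^e(jb^2+1)&&\text{for all }n\text{ and all }j\ge\delta\,;\\
\label{lower}
\varepsilon_n(j)&\ge n-\delta&&\text{for }j>n\ge\delta\,.
\end{align}

Next we place the complexes $K\otimes_RC_j$ in one algebraic family. For some $a>e$
the subcomplex of $K$ with terms $\mf m^{a-i}K_i$ is exact, by a theorem of Serre;
see \cite[(4.1.6)]{Av}. Let $\overline K$ be the quotient; it is annihilated by
$\mf m^a$. The complex $L^{(j)}=\overline K\otimes_RF^{(j)}$ is quasi-isomorphic to
$K\otimes_RC_j$, which has no homology above degree $e$, and hence to its truncation
\[
N^{(j)}=\quad 0\to\CC_e(L^{(j)})\to L^{(j)}_{e-1}\to\dots\to L^{(j)}_0\to0\,.
\]
Choose an infinite set $J$ of integers $j\ge\delta$ on which the numbers
$b_j,\dots,b_{j+e+1}$ and $\ell(\CC_e(L^{(j)}))$ are constant.

A composition series of $R/\mf m^a$ provides elements $r_1,\dots,r_m$ such that each
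element of that ring has the form $\sum[z_i]r_i$. Thus the first $e+1$ differentials
of $F^{(j)}$, reduced modulo $\mf m^a$, are described by a point $z^{(j)}\in k^s$, with
$s$ independent of $j\in J$. In degrees at most $e+1$ the modules of $L^{(j)}$ do not
depend on $j$, and the differentials are the values at $z^{(j)}$ of fixed families
of maps as in Lemma~\ref{semicontinuity}.

Let $P$ be a minimal free resolution of $k$, and index $Q=\Hom_R(P,N^{(j)})$
cohomologically. The lengths $q_n=\ell(Q^n)$ do not depend on $j\in J$. The cokernel
of $Q^{n-1}\to Q^n$ is that of the map
\[
\Hom_R(P,L^{(j)}_{\le e})^{n-1}\oplus\Hom_R(P_{n+e},L^{(j)}_{e+1})
\longrightarrow\Hom_R(P,L^{(j)}_{\le e})^{n}
\]
induced by the differentials. By Lemma~\ref{semicontinuity}, its length is
$\gamma_n(z^{(j)})$ for an upper semicontinuous function $\gamma_n$ on $k^s$. Counting
lengths, one gets
\[
\varepsilon_n(j)=\ell(\HH^n(Q))=\gamma_n(z^{(j)})+\gamma_{n+1}(z^{(j)})-q_{n+1}\,.
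\]
So there is a closed set $\Omega_n\subseteq k^s$ such that, for $j\in J$, one has
$z^{(j)}\in\Omega_n$ if and only if $\varepsilon_n(j)\ge n-\delta$.

Let $\Theta_n$ be the closure of $\{z^{(j)}\mid j\in J,\ j>n\}$. By \eqref{lower} it lies
in $\Omega_n$ for $n\ge\delta$. The sets $\Theta_n$ descend, so they are constant from
some $n_0\ge\delta$ on. Fix $j\in J$ with $j>n_0$. For every $n\ge n_0$ one has
$z^{(j)}\in\Theta_{n_0}=\Theta_n\subseteq\Omega_n$, that is,
$\varepsilon_n(j)\ge n-\delta$. This contradicts \eqref{upper}.
\end{proof}

\section{Totally Acyclic Complexes}

Here we convert elements of $\Ext_R^n(k,R)$ into morphisms of totally acyclic
complexes. The goal is Proposition~\ref{independence}, which produces as many
independent morphisms as we wish. The following standard facts are used freely;
see \cite{AM,Bu}.

\begin{chunk}
\label{stable}
Let $\cK$ be the homotopy category of totally acyclic complexes, and write $[X,T]$
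for its morphism sets. It is triangulated by mapping cones. Each functor $\CC_i$
induces an equivalence from $\cK$ to the quotient of $\cG(R)$ by the maps that factor
through free modules. In particular, the $R$-modules $[X,T]$ are finite.

Every object of $\cK$ is isomorphic to a \emph{minimal} complex $X$, meaning one
with $\partial(X)\subseteq\mf mX$. If $X$ is minimal and non-zero, then $X_i\ne0$ for
all $i$. If $P$ is a bounded complex of finite free modules, then $X\otimes_RP$ has a
finite filtration by shifts of $X$, so it is totally acyclic.

Set $V(T)=\HH_0(T\otimes_Rk)$. This is a homological functor on $\cK$, and
$\rank_kV(T)\le\nu(\CC_0(T))$. For $g\in[T,T']$ and $v\in V(T)$ we write $gv$ in place
of $V(g)(v)$.
\end{chunk}

Let $I$ be a minimal injective resolution of $R$, with $I^n$ in homological degree
$-n$. The differential of $\Hom_R(k,I)$ is zero, so $\Ext^n_R(k,R)=\Hom_R(k,I^n)$.

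\begin{lemma}
\label{morphisms}
Let $X$ be in $\cK$, let $n\ge0$, and set $M=\CC_{1-n}(X)$. There is an isomorphism,
natural in $X$ and in $T\in\cK$,
\[
[X,T]\cong\HH_{-n}\big(T\otimes_R\Hom_R(M,I)\big)\,.
\]
\end{lemma}

\begin{proof}
The module $\CC_{1-n}(T)$ is isomorphic to the cycles in $T_{-n}$, and a map to it
factors through a free module if and only if it factors through $T_{1-n}$. Thus
\ref{stable} identifies $[X,T]$ with the homology in degree $-n$ of
$\Hom_R(M,T)=T\otimes_R\Hom_R(M,R)$.

Since $\Ext^i_R(M,R)=0$ for $i\ge1$, the cone $L$ of $\Hom_R(M,R)\to\Hom_R(M,I)$ is
exact. As $L_i=0$ for $i\gg0$, it is an increasing union of bounded exact
subcomplexes. The tensor product of a complex of free modules with a bounded exact
complex is exact, so $T\otimes_RL$ is exact.
\end{proof}

The next construction is akin to the description of the bounded cohomology of $k$
given by Avramov and Veliche \cite{AV}.

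\begin{chunk}
\label{theta}
Keep the notation of Lemma~\ref{morphisms}. For $\eta\in\Hom_R(k,I^n)$ and
$x\in\Hom_R(M,k)$, the composite $\eta x$ is a cycle of degree $-n$ in $\Hom_R(M,I)$,
and it is annihilated by $\mf m$. The assignment $v\mapsto v\otimes\eta x$ thus induces
a map
\[
\theta_{\eta,x}\colon V(T)\longrightarrow[X,T]\,.
\]
The element $\theta_{\eta,x}(v)$ is annihilated by $\mf m$, and is $k$-linear in each of
$\eta$, $x$, and $v$. When $X$ is minimal, composition makes $\Hom_R(M,k)$ a right
module over $[X,X]$. Naturality in Lemma~\ref{morphisms} gives
\begin{align}
\label{left}
g\circ\theta_{\eta,x}(v)&=\theta_{\eta,x}(gv)&&\text{for }g\in[T,T']\,;\\
\label{right}
\theta_{\eta,x}(v)\circ g&=\theta_{\eta,xg}(v)&&\text{for }g\in[X,X]\text{ and }X\text{ minimal.}
\end{align}
\end{chunk}

These morphisms are detected by a trace.

\begin{lemma}
\label{trace}
Keep the notation of {\rm\ref{theta}}. Let $P$ be the part in degrees $0,\dots,n+1$ of
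a minimal free resolution of $k$, with $P_0=R$. If $T\in\cK$ is minimal and
$\psi\colon T\otimes_RP\to M$ is a morphism of complexes, then there is an $R$-linear map
$\tau\colon[X,T]\to\Ext^n_R(k,R)$ with
\[
\tau(\theta_{\eta,x}(v))=x(\psi(v\otimes1))\,\eta
\qquad\text{for all $\eta$, $x$, and $v\in T_0$.}
\]
\end{lemma}

\begin{proof}
The adjoint of $\psi$ and composition of maps give morphisms of complexes
\[
T\otimes_R\Hom_R(M,I)\to\Hom_R(P,M)\otimes_R\Hom_R(M,I)\to\Hom_R(P,I)\,.
\]
The augmentation $\epsilon\colon P\to k$ induces an isomorphism of $\Ext^n_R(k,R)$ with
$\HH_{-n}(\Hom_R(P,I))$, because its kernel has homology only in degree $n+1$. Let
$\tau$ be the resulting map in homology. For $v\in T_0$ the map $\psi(v\otimes-)$
vanishes on $P_{\ge1}$ for degree reasons, so $v\otimes\eta x$ is sent to
$x(\psi(v\otimes1))\,\eta\epsilon$.
\end{proof}

We apply the trace twice, first with a prescribed target and then with a prescribed
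source.

\begin{lemma}
\label{target}
For each minimal $W\in\cK$ there exist $U\in\cK$ and a natural transformation
$\omega\colon V\to[U,-]$ that is injective on $V(W)$.
\end{lemma}

\begin{proof}
Take $n=\depth R$ and a non-zero $\eta\in\Ext^n_R(k,R)$. With $P$ as in
Lemma~\ref{trace}, set $X=\Sigma^{1-n}(W\otimes_RP)$. Then $M=\CC_0(W\otimes_RP)$, and we
let $\psi\colon W\otimes_RP\to M$ be the canonical map. By minimality,
$v\mapsto\psi(v\otimes1)$ induces an injection $V(W)\to M\otimes_Rk$. Choose a basis
$x_1,\dots,x_s$ of $\Hom_R(M,k)$. Lemma~\ref{trace} shows that $U=X^s$ and
$\omega=(\theta_{\eta,x_1},\dots,\theta_{\eta,x_s})$ have the stated property.
\end{proof}

\begin{lemma}
\label{source}
In the notation of {\rm\ref{theta}}, let $X$ be minimal and $x_0\in\Hom_R(M,k)$
non-zero. There exist $Y'\in\cK$, an element $y'\in V(Y')$, a pairing
$\langle-,-\rangle\colon\Hom_R(M,k)\times V(Y')\to k$, and an $R$-linear map
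$\tau\colon[X,Y']\to\Ext^n_R(k,R)$, such that
\[
\tau(\theta_{\eta,x}(v))=\langle x,v\rangle\,\eta\qquad\text{and}\qquad\langle x_0,y'\rangle=1\,.
\]
\end{lemma}

\begin{proof}
With $P$ as in Lemma~\ref{trace}, set $Y'=\Sigma^{n-1}X\otimes_R\Hom_R(P,R)$. Evaluation,
followed by the canonical map, is a morphism
$\psi\colon Y'\otimes_RP\to\Sigma^{n-1}X\to M$. Apply Lemma~\ref{trace}, and set
$\langle x,v\rangle=x(\psi(v\otimes1))$. For $y'$ take the class of
$u\otimes\mathrm{id}_{P_0}$, where $u\in X_{1-n}$ is an element whose image in $M$ is
sent to $1$ by $x_0$.
\end{proof}

\begin{chunk}
\label{subfunctors}
Fix a non-zero minimal complex $X\in\cK$, and set $\cE=[X,X]$. Define a subfunctor of
$V$ by
\[
V^\circ(T)=\{v\in V(T)\mid gv=0\text{ for all }g\in[T,\Sigma X]\}\,.
\]
Given $n\ge0$, a simple $\cE$-submodule $\Xi$ of $\Hom_R(\CC_{1-n}(X),k)$, and
elements $\eta_1,\dots,\eta_r$ of $\Ext^n_R(k,R)$, set
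\[
S_i(T)=\sum_{x\in\Xi}\theta_{\eta_i,x}(V^\circ(T))\qquad\text{and}\qquad
S(T)=\sum_{i=1}^rS_i(T)\,.
\]
By \eqref{left}, these are subfunctors of $[X,-]$. By \eqref{right}, each $S_i(T)$ is
a quotient of the $\cE$-module $\Xi\otimes_kV^\circ(T)$. Thus $S(T)$ is a finite direct
sum of copies of $\Xi$.
\end{chunk}

We use $V^\circ$ rather than $V$ because it disregards the generators that are added
when one takes the cone of a morphism out of $X$.

\begin{proposition}
\label{independence}
Assume that $R$ is not Gorenstein, and let $r\ge1$. One can choose $n$, $\Xi$, and
$\eta_1,\dots,\eta_r$ in {\rm\ref{subfunctors}}, together with $x_0\in\Xi$, a complex
$Y\in\cK$, and $y\in V^\circ(Y)$, so that
\[
\theta_{\eta_i,x_0}(y)\notin\sum_{j\ne i}S_j(Y)\qquad\text{for }i=1,\dots,r\,.
\]
\end{proposition}

\begin{proof}
Let $U$ and $\omega$ be given by Lemma~\ref{target} for $W=\Sigma X$. Let $b$ be an
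upper bound for the four numbers
\[
\rank_k(\cE/\mf m\cE)\,,\quad\rank_kV(\Sigma U)\,,\quad
\rank_k\Hom_R(k,[X,\Sigma U])\,,\quad\nu([X,U])\,.
\]
None of them involves $n$. By Theorem~\ref{bass} we can choose $n$ so that
$N=\Ext^n_R(k,R)$ satisfies
\begin{equation}
\label{large}
\rank_kN>b^3+b+2r(b^2+1)\,.
\end{equation}
The space $\Hom_R(\CC_{1-n}(X),k)$ is non-zero. Choose a simple $\cE$-submodule $\Xi$
and a non-zero $x_0\in\Xi$. As $\Xi$ is cyclic, one has $\rank_k\Xi\le b$.

Take $Y'$, $y'$, and $\tau$ from Lemma~\ref{source}, complete $h=\omega(y')$ to an exact
triangle
\[
U\xra{\ h\ }Y'\xra{\ \iota\ }Y\xra{\ p\ }\Sigma U\,,
\]
and set $y=\iota y'$. For each $g\in[Y,\Sigma X]$ one has $\omega(gy)=g\iota h=0$, and so
$gy=0$. Thus $y$ is in $V^\circ(Y)$.

We now measure how much of $\tau$ survives the passage from $Y'$ to $Y$. Set
\begin{align*}
N'&=\{\eta\in N\mid\theta_{\eta,x}(w)=0\text{ for all }x\in\Xi\text{ and }w\in V(\Sigma U)\}\,,\\
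N''&=\tau(h\circ[X,U])\,.
\end{align*}
The elements $\theta_{\eta,x}(w)$ lie in the socle of $[X,\Sigma U]$, so $N'$ has
codimension at most $b^3$ in $N$. The rank of $N''$ is at most $b$. Let
$\kappa\colon N'\to N/N''$ be the canonical map.

Let $H$ be the kernel of $[X,p]\colon[X,Y]\to[X,\Sigma U]$. The triangle identifies $H$
with $[X,Y']/h\circ[X,U]$, so $\tau$ induces a map $\overline\tau\colon H\to N/N''$. For
$\eta\in N'$, $x\in\Xi$, and $v\in V(Y)$, formula \eqref{left} gives
$p\circ\theta_{\eta,x}(v)=\theta_{\eta,x}(pv)=0$. We therefore have linear maps
\[
\lambda_{x,v}\colon N'\to N/N''\,,\qquad\lambda_{x,v}(\eta)=\overline\tau(\theta_{\eta,x}(v))\,,
\]
which depend bilinearly on $(x,v)$. For $v'\in V(Y')$ one has
$\lambda_{x,\iota v'}=\langle x,v'\rangle\kappa$; in particular, $\lambda_{x_0,y}=\kappa$. The
codimension of $\iota V(Y')$ in $V(Y)$ is at most $b$. Hence the span $\cL$ of all the
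maps $\lambda_{x,v}$ has rank at most $b^2+1$.

We choose, by induction on $i$, elements $\eta_i\in N'$ and linear forms $\pi_i$ on
$N/N''$ such that
\[
\pi_i\kappa(\eta_i)=1\qquad\text{and}\qquad
\pi_i\lambda(\eta_j)=0=\pi_j\lambda(\eta_i)\quad\text{for }j<i\text{ and }\lambda\in\cL\,.
\]
The common kernel in $N'$ of the forms $\pi_j\lambda$ with $j<i$ has codimension at most
$b^3+r(b^2+1)$ in $N$. The preimage in $N$ of $D=\sum_{j<i}\cL(\eta_j)$ has rank at most
$b+r(b^2+1)$. By \eqref{large}, that kernel contains an element $\eta_i$ with
$\kappa(\eta_i)\notin D$. Let $\pi_i$ be a form that vanishes on $D$ and sends
$\kappa(\eta_i)$ to $1$. This completes the induction.

Every $S_j(Y)$ lies in $H$. The map $\pi_i\overline\tau$ vanishes on $S_j(Y)$ for
$j\ne i$, and it sends $\theta_{\eta_i,x_0}(y)$ to $1$.
\end{proof}

\section{Totally Reflexive Modules}

This section contains the proof of Theorem~\ref{theorem1}. Modules over an algebra are
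first encoded as configurations of subspaces, and those are then realized by the
functors $S_1,\dots,S_r$.

\begin{chunk}
\label{systems}
Fix $r\ge4$. A \emph{system} $\mathbf W=(W;W_1,\dots,W_r)$ is a $k$-vector space of finite
rank with $r$ subspaces; morphisms are linear maps that respect the subspaces. Let
$\Gamma$ be the free algebra $k\langle u_4,\dots,u_r\rangle$, and set $u_3=1$. For $A$ in
$\fmod\Gamma$ there is a natural exact sequence of vector spaces
\[
0\to A^{r-2}\xra{\ \alpha\ }A^r\xra{\ \beta\ }A^2\to0\,,
\]
where, with sums taken over $3\le i\le r$,
\begin{align*}
\alpha(a_3,\dots,a_r)&=\big(-\textstyle\sum a_i,\,-\sum u_ia_i,\,a_3,\dots,a_r\big)\,,\\
\beta(a_1,\dots,a_r)&=\big(a_1+\textstyle\sum a_i,\ a_2+\sum u_ia_i\big)\,.
\end{align*}
Let $\mathbf B(A)$ be the system formed by $A^2$ and the images of the $r$ summands of
$A^r$. These are $A\oplus0$, $0\oplus A$, and the graphs of $u_3,\dots,u_r$.
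\end{chunk}

The functor $\mathbf B$ is classical; see Brenner \cite{Br}. We need a left inverse
that is defined on all systems, and obtain one from the method of linear relations of
Gelfand and Ponomarev \cite{GP}.

\begin{lemma}
\label{retraction}
There is a $k$-linear functor $\rho$ from systems to $\fmod\Gamma$, with
$\rho\mathbf B$ isomorphic to the identity and $\rank_k\rho(\mathbf W)\le\rank_kW_1$.
\end{lemma}

\begin{proof}
For $4\le i\le r$ consider the subspace
\[
\mathcal R_i=\{(v,v')\in W_1\times W_1\mid v+w\in W_i\text{ and }v'+w\in W_3
\text{ for some }w\in W_2\}\,.
\]
Let $W^\sharp$ be the largest subspace of $W_1$ such that for all $v\in W^\sharp$ and all
$i$ there is a $v'\in W^\sharp$ with $(v,v')\in\mathcal R_i$. It exists because this
property is preserved by sums. Let $W^\flat$ be the smallest subspace of $W^\sharp$ such
that $v\in W^\flat$, $v'\in W^\sharp$, and $(v,v')\in\mathcal R_i$ imply $v'\in W^\flat$. Each
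$\mathcal R_i$ then induces an endomorphism of $\rho(\mathbf W)=W^\sharp/W^\flat$, which we
take as the action of $u_i$.

A morphism $\mathbf W\to\mathbf W'$ respects the relations $\mathcal R_i$. It maps
$W^\sharp$ into $W'^\sharp$ by maximality of the latter, and then $W^\flat$ into $W'^\flat$
by minimality of the former. So $\rho$ is a functor. For $\mathbf B(A)$ the relation
$\mathcal R_i$ is the graph of $u_i$ on $W_1=A$, whence $W^\sharp=A$ and $W^\flat=0$.
\end{proof}

\begin{lemma}
\label{realization}
Assume that $R$ is not Gorenstein and $\cK\ne0$. There exist an $R$-linear functor
$\mathbf W$ from $\cK$ to systems, a system $\mathbf J$, positive integers $c'$ and $d$,
and a complex $Z(A)\in\cK$ for each $A$ in $\fmod\Gamma$, such that:
\begin{enumerate}[\quad\rm(a)]
\item There are isomorphisms $\mathbf W(Z(A))\cong\mathbf B(A)^d\oplus(\mathbf J\otimes_kA)$.
Under them, for each $\Gamma$-linear map $a\colon A\to A'$ the morphism
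$\mathbf B(a)^d\oplus(\mathbf J\otimes_ka)$ is induced by a morphism
$Z(a)\colon Z(A)\to Z(A')$.
\item $\rank_RZ(A)_0\le c'\rank_kA$ and $\rank_k\mathbf W(T)_1\le d\rank_kV(T)$.
\item If $k$ is algebraically closed, then $d=1$.
\item If $R$ has a coefficient field, then $Z$ is an exact functor from $\fmod\Gamma$ to
the category of complexes.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a non-zero minimal $X\in\cK$ and the data given by
Proposition~\ref{independence}. For $T\in\cK$ let $\mathbf S(T)$ be the $\cE$-module
$S(T)$ with its submodules $S_1(T),\dots,S_r(T)$, and set
\[
\mathbf W(T)=\Hom_\cE(\Xi,\mathbf S(T))\qquad\text{and}\qquad d=\rank_k\End_\cE(\Xi)\,.
\]
Schur's Lemma gives (c). The second inequality in (b) holds because $S_1(T)$ is a
quotient of the semisimple module $\Xi\otimes_kV^\circ(T)$.

Define $\cE$-linear maps $\phi_i\colon\Xi\to S_i(Y)$ by $\phi_i(x)=\theta_{\eta_i,x}(y)$, and
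set $f_i=\phi_i(x_0)$. Since $\Xi$ is simple, Proposition~\ref{independence} shows that
$\phi_i$ is injective and that its image meets $\sum_{j\ne i}S_j(Y)$ trivially. As
$S(Y)$ is semisimple, there is a submodule $H_i$ with
\begin{equation}
\label{splitting}
S(Y)=\phi_i(\Xi)\oplus H_i\qquad\text{and}\qquad S_j(Y)\subseteq H_i\quad\text{for }j\ne i\,.
\end{equation}
It follows that $S_i(Y)=\phi_i(\Xi)\oplus(S_i(Y)\cap H_i)$. Let $\mathbf H_i$ be the module
$H_i$ with its submodules $S_j(Y)\cap H_i$, and set
$\mathbf J=\bigoplus_i\Hom_\cE(\Xi,\mathbf H_i)$.

Let $A$ be a $\Gamma$-module of rank $q$, with a chosen basis, and set $m=(r-2)q$. Let
$\alpha_i\colon A^{r-2}\to A$ be the components of $\alpha$. Since $\mf mf_i=0$ in $[X,Y]$,
multiplying the matrix of $\alpha_i$ by $f_i$ gives a morphism $X^m\to Y^q$ in $\cK$. Let
$f_A$ be the morphism with these $r$ components, and let $Z(A)$ be the mapping cone
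of a representative:
\[
X^m\xra{\ f_A\ }Y^{rq}\xra{\ \zeta\ }Z(A)\longrightarrow\Sigma X^m\,.
\]
The first inequality in (b) holds with $c'=r(\rank_RY_0+\rank_RX_{-1})$.

We claim that
\begin{equation}
\label{nonew}
V^\circ(Z(A))=\zeta\,V^\circ(Y^{rq})\,.
\end{equation}
The inclusion $\supseteq$ holds by functoriality. Let $v$ be in $V^\circ(Z(A))$. Its image
in $V(\Sigma X^m)$ is zero, so $v=\zeta v'$ for some $v'\in V(Y^{rq})$. For every
$g\in[Y,\Sigma X]$ one has $gf_i=\theta_{\eta_i,x_0}(gy)=0$, because $y$ is in $V^\circ(Y)$.
Hence every morphism $g\colon Y^{rq}\to\Sigma X$ satisfies $gf_A=0$, and so factors as
$g'\zeta$. Then $gv'=g'v=0$. Thus $v'$ is in $V^\circ(Y^{rq})$, which proves the claim.

By \eqref{nonew} and \eqref{left}, the module $S_j(Z(A))$ is the image of
$S_j(Y^{rq})=S_j(Y)\otimes_kA^r$ under $[X,\zeta]$. The kernel of $[X,\zeta]$ is
$f_A\circ\cE^m$. Since $f_i\circ g=\phi_i(x_0g)$ for $g\in\cE$, and $x_0\cE=\Xi$, this kernel
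is the image of
\[
(\phi_i\otimes\alpha_i)_{i}\colon\Xi\otimes_kA^{r-2}\longrightarrow
\bigoplus_{i=1}^rS(Y)\otimes_kA\,.
\]
Decompose the $i$th summand on the right by means of the $i$th splitting in
\eqref{splitting}. The target becomes
\[
(\Xi\otimes_kA^r)\oplus\bigoplus_{i=1}^r(H_i\otimes_kA)\,.
\]
In these terms the kernel is $\Xi\otimes_k\alpha(A^{r-2})$, while $S_j(Y)\otimes_kA^r$ is the
direct sum of the $j$th summand of $\Xi\otimes_kA^r$ and the modules
$(S_j(Y)\cap H_i)\otimes_kA$. The exact sequence in \ref{systems} now gives
\[
\mathbf S(Z(A))\cong(\Xi\otimes_k\mathbf B(A))\oplus\bigoplus_{i=1}^r(\mathbf H_i\otimes_kA)\,.
\]
Applying $\Hom_\cE(\Xi,-)$ yields the isomorphism in (a).

Let $a\colon A\to A'$ be $\Gamma$-linear, and lift its matrix to $R$. The lift acts
diagonally on the sources and on the targets of $f_A$ and $f_{A'}$. The resulting
square commutes in $\cK$, because $\alpha$ is natural and $\mf mf_i=0$. Complete it to a
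morphism of triangles, with third component $Z(a)$. The map $\mathbf S(Z(a))$ is
induced by $S(Y)\otimes_ka^r$, and this finishes the proof of (a).

If $k\subseteq R$ is a coefficient field, choose chain maps representing
$f_1,\dots,f_r$ once and for all, and take for $Z(A)$ the cone of
$(f_i\otimes\alpha_i)_i\colon X\otimes_kA^{r-2}\to Y\otimes_kA^r$. This is an exact functor
of $A$, as asserted in (d).
\end{proof}

The following result includes Theorem~\ref{theorem1}.

\begin{theorem}
\label{maintheorem}
Assume that $R$ is not Gorenstein and has a non-free totally reflexive module,
and let $\Lambda$ be a finitely generated $k$-algebra. There exist an $R$-linear
functor $\Psi\colon\cG(R)\to\fmod\Lambda$, positive integers $c$ and $d$, and a totally
reflexive module $\Phi(A)$ for each $A$ in $\fmod\Lambda$, such that:
\begin{enumerate}[\quad\rm(a)]
\item There are isomorphisms $\Psi\Phi(A)\cong A^d$. Under them, for each
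$\Lambda$-linear map $a\colon A\to A'$ the map $a^d$ is induced by a homomorphism
$\Phi(A)\to\Phi(A')$.
\item $\nu(\Phi(A))\le c\rank_kA$ and $\rank_k\Psi(M)\le c\,\nu(M)$ for all $A$ and $M$.
\item If $k$ is algebraically closed, then $d=1$.
\item If $R$ has a coefficient field, then $\Phi$ is an exact functor and the
isomorphism in {\rm(a)} is natural.
\end{enumerate}
\end{theorem}

By the Krull--Schmidt Theorem in $\fmod\Lambda$, part (a) shows that $\Phi(A)$ determines
$A$. In particular, the number of parameters on which indecomposable totally
reflexive modules depend grows at least quadratically with their size:

\begin{corollary}
\label{maincorollary}
For $R$ as in the theorem there is an integer $c$ with the following property. For
each $n\ge1$ there exist pairwise non-isomorphic indecomposable totally reflexive
modules $M_z$, indexed by all $n\times n$ matrices $z$ over $k$, with
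$n/c\le\nu(M_z)\le cn$.
\end{corollary}

\begin{proof}
Take $\Lambda=k\langle t_1,t_2,t_3\rangle$. Let $A_z$ be $k^n$, with $t_1$ acting as a nilpotent
Jordan block, $t_2$ as its transpose, and $t_3$ as $z$. The first two matrices generate
the full matrix algebra, so the modules $A_z$ are simple and pairwise non-isomorphic.
Let $M_z$ be an indecomposable summand of $\Phi(A_z)$ with $\Psi(M_z)\ne0$. Then
$\Psi(M_z)$ is a non-zero sum of copies of $A_z$, so $M_z$ determines $z$. The bounds
come from (b).
\end{proof}

\begin{Remark}
Neither hypothesis on $R$ can be dropped. Over the Gorenstein rings $k[x]/(x^n)$ and
$k[x,y]/(x^2,y^2)$ all finite modules are totally reflexive, and the representation
type is finite and tame, respectively. Over a Golod ring that is not a hypersurface,
every totally reflexive module is free; see \cite{AM}.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
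Suppose that $\Lambda$ is generated by $s$ elements. Set $r=s+5$, so that $\Gamma$ has
$s+2$ generators, and apply Lemma~\ref{realization}. What remains is to remove the
summand $\mathbf J\otimes_kA$.

Choose an integer $l>\rank_k\rho(\mathbf J)$. The matrix algebra $\mathrm M_l(\Lambda)$ is
generated by the $s$ generators of $\Lambda$, viewed as scalar matrices, a nilpotent
Jordan block, and its transpose. This gives an isomorphism
$\Gamma/\mf a\cong\mathrm M_l(\Lambda)$ for some ideal $\mf a$. Thus $A^l$ is a $\Gamma$-module
for each $\Lambda$-module $A$. With $e_{11}$ the first matrix unit, define
\[
\sigma\colon\fmod\Gamma\to\fmod\Lambda\qquad\text{by}\qquad\sigma(L)=e_{11}(L/\mf aL)\,.
\]
One has $\sigma(A^l)\cong A$ naturally, and $l\cdot\rank_k\sigma(L)\le\rank_kL$. In
particular, $\sigma\rho(\mathbf J)=0$.

By \ref{stable} there is an $R$-linear functor $M\mapsto T^M$ from $\cG(R)$ to $\cK$, with
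$\CC_0(T^M)=M$ and with natural isomorphisms $T^{\CC_0(T)}\cong T$. Set
\[
\Psi(M)=\sigma\rho\mathbf W(T^M)\qquad\text{and}\qquad\Phi(A)=\CC_0(Z(A^l))\,.
\]
The functor $\sigma\rho$ is additive, so it annihilates $\mathbf J\otimes_kA^l$.
Lemmas~\ref{realization}(a) and \ref{retraction} therefore give
\[
\Psi\Phi(A)\cong\sigma\rho\big(\mathbf B(A^l)^d\big)\cong\sigma(A^l)^d\cong A^d\,,
\]
and show that $\CC_0(Z(a^l))$ induces $a^d$. This proves (a). Part (b) holds with
$c=\max\{c'l,d\}$, by Lemma~\ref{realization}(b) and the inequalities in \ref{stable}
and Lemma~\ref{retraction}. Parts (c) and (d) follow from the corresponding parts of
Lemma~\ref{realization}, since $\CC_0$ takes short exact sequences of exact complexes
to short exact sequences.
\end{proof}

\begin{remark}
The modules $\Phi(A)$ can be built from any given non-free totally reflexive module
$G$. Indeed, take for $X$ a minimal complex isomorphic to $T^G$. The complexes $U$,
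$Y'$, $Y$, and $Z(A)$ have finite filtrations by shifts of $X$, so $\Phi(A)$ is an
iterated extension of syzygies and cosyzygies of $G$. If $X$ is first tensored with
the Koszul complex on generators of $\mf m$, then each $\Phi(A)$ is, in addition,
locally free on the punctured spectrum.
\end{remark}

\section{Representation Type}
\label{sec:type}

We close by relating Theorem~\ref{maintheorem} to the usual notions of wild and tame;
see Drozd \cite{Dr}. Over a henselian local ring, every indecomposable finite module
has a local endomorphism ring. This is what is needed for Theorem~\ref{theorem2},
which is part of the next statement.

\begin{theorem}
\label{equivalence}
Let $R$ be henselian and not Gorenstein, with $k$ algebraically closed, and assume
that $R$ has a non-free totally reflexive module. For every finitely generated
$k$-algebra $\Lambda$ there are totally reflexive modules $M_A$, for $A$ in
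$\fmod\Lambda$, such that $\Psi(M_A)\cong A$ and $\Psi$ is a representation equivalence
from the full subcategory that they form to $\fmod\Lambda$.

Moreover, $\End_\Lambda(A)$ is the quotient of $\End_R(M_A)$ by an ideal contained in
the Jacobson radical. In particular, $M_A$ is indecomposable if and only if $A$ is.
\end{theorem}

\begin{proof}
Take $\Phi$ and $\Psi$ from Theorem~\ref{maintheorem}; here $d=1$. Decompose $\Phi(A)$ into
indecomposable modules, and let $M_A$ be the sum of those not annihilated by $\Psi$.
The inclusion $M_A\to\Phi(A)$ and the projection onto $M_A$ become inverse isomorphisms
under $\Psi$. By Theorem~\ref{maintheorem}(a), the restriction of $\Psi$ to the modules
$M_A$ is thus dense and full.

Let $g$ be an endomorphism of $M_A$ with $\Psi(g)=0$. Its components between the
indecomposable summands of $M_A$ are annihilated by $\Psi$, so none of them is an
isomorphism. Hence $g$ lies in the Jacobson radical of $\End_R(M_A)$. This proves the
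assertions on endomorphism rings.

Finally, let $g\colon M_A\to M_{A'}$ be such that $\Psi(g)$ is invertible. By fullness
there is a $g'$ with $\Psi(g')=\Psi(g)^{-1}$. Then $1-g'g$ and $1-gg'$ lie in the
respective radicals, so $g$ is invertible.
\end{proof}

\begin{chunk}
Let $R$ be a local algebra of finite rank over an algebraically closed field $k$. A
\emph{family} over an affine variety $\mathcal P$ is a module over
$R\otimes_kk[\mathcal P]$ that is finite free over $k[\mathcal P]$; its \emph{members} are
its fibers at closed points. The category $\cG(R)$ is \emph{tame} if for each $n$
there are finitely many families over curves such that each indecomposable totally
reflexive module of length $n$ is isomorphic to a member of one of them. This
includes the case of finite type.
\end{chunk}

\begin{theorem}
\label{tame}
Let $R$ be a local algebra of finite rank over an algebraically closed field. If
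$\cG(R)$ is tame, then $R$ is Gorenstein or every totally reflexive $R$-module is free.
\end{theorem}

\begin{proof}
Suppose that neither conclusion holds, and let $A_z$, for $z\in k^{n\times n}$, be the
modules in the proof of Corollary~\ref{maincorollary}. The modules $\Phi(A_z)$ are
pairwise non-isomorphic and have length at most $m=cn\,\ell(R)$. By construction, they
are the cokernels of a matrix over $R$ whose entries are polynomials in $z$.

A module of length at most $m$ is a sum of at most $m$ indecomposable modules.
Tameness thus provides finitely many families, over varieties of dimension at most
$m$, whose members include all the $\Phi(A_z)$ up to isomorphism. Let $\mathcal P$ be the
disjoint union of these varieties. By Chevalley's Theorem, the pairs $(z,p)$ for
which $\Phi(A_z)$ is isomorphic to the member at $p$ form a constructible subset of
$k^{n\times n}\times\mathcal P$. It maps onto $k^{n\times n}$ and injectively to $\mathcal P$.
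Hence $n^2\le cn\,\ell(R)$, which is false for large $n$.
\end{proof}

\end{document}
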